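\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sine}{\mathsf{Sine}}
\newcommand{\OPE}{\mathsf{OPE}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\hh}{\mathfrak h}

\title{\large\bfseries HIDDEN DETERMINANTAL STRUCTURE AND BKT TRANSITION\\ FOR MULTI-COMPONENT LOG-GASES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove large-distance asymptotics, with exact amplitudes, for the pair correlations of two multi-component log-gases: the two-component plasma with exponents $(\beta,\beta,\beta+2)$, for every $\beta>0$ and every concentration, and the $SU(n)$ Calogero--Sutherland gas at every admissible attractive coupling. The first undergoes a Berezinskii--Kosterlitz--Thouless (BKT) transition at $\beta=2$. The proofs rest on new models with independent Verblunsky coefficients, in which these gases are conditionally determinantal. In particular, the circular $\beta$-ensemble is a mixture of orthogonal polynomial ensembles of non-atomic measures exactly when $\beta\le2$, and we identify a mixing law explicitly.
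\end{abstract}

\section{Introduction}
\subsection{Setting and main results}

A generalised plasma is a system of points $z_j$ on the unit circle $\T$, each with a species label $s(j)$, whose joint density is proportional to
\begin{equation}\label{eq:plasma}
\prod_{j<k}|z_j-z_k|^{2g_{s(j)s(k)}}
\end{equation}
for a symmetric matrix $g$. With one species and $g=\beta/2$ this is the circular $\beta$-ensemble, whose bulk limit is $\Sine_\beta$.

Building on work of Qu and Valk\'o \cite{QV}, Assiotis \cite[Theorem 1.1]{A} recently proved the BKT transition predicted by Forrester for the truncated pair correlation $\hh_\beta$ of $\Sine_\beta$. At unit intensity, $\hh_\beta(r)\sim-1/(\pi^2\beta r^2)$ for $\beta<2$, whereas
\begin{equation}\label{eq:assiotis}
\hh_\beta(r)=2\Gamma(1+2/\beta)^2\,\frac{\cos x}{x^{4/\beta}}+o(x^{-4/\beta}),\qquad \beta>2 .
\end{equation}
Here and throughout, $x=2\pi r$.

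The theory behind this prediction, due to Haldane \cite{H}, extends to mixtures; see \cite{HH,KYA}. If the species have densities $\rho_s$, the non-oscillating part of their pair correlation should be $-2(g^{-1})_{ss'}/x^2$ to leading order. Each integer vector $m\ne0$ should contribute an oscillation of frequency $\sum_sm_s\rho_s$ and decay exponent $2m^{\mathsf T}g^{-1}m$. We study two classical families, both of which are ground-state laws of multi-component Calogero--Sutherland models \cite{F,HH}.

\medskip\noindent
\textbf{Model A} (two-component plasma). Let $\beta>0$ and $a=\beta/2$. There are $M$ points, $N$ of species $1$ and $M-N$ of species $0$, and
\[
g_{00}=g_{01}=a,\qquad g_{11}=a+1 .
\]
We let $M\to\infty$ with $N/M\to\rho\in(0,1)$, and put $\rho_1=\rho$, $\rho_0=1-\rho$. This family interpolates between the circular ensembles with parameters $\beta$ and $\beta+2$.

\medskip\noindent
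\textbf{Model B} ($SU(n)$ gas). There are $n\ge1$ species with $N$ points each, and
\[
g_{ss'}=\delta_{ss'}-\gamma,\qquad 0<\gamma<1/n .
\]
These are all the attractive couplings for which $g$ is positive definite. We put $M=N$, $\rho=\rho_s=1$ and $\kappa=\gamma/(1-n\gamma)$, so that $(g^{-1})_{ss'}=\delta_{ss'}+\kappa$.

\medskip
Model A was solved at $\beta=2$ by Forrester and Jancovici \cite{FJ}, and Forrester and Sinclair \cite{FS} showed that it is Pfaffian there. For the $SU(n)$ gas, exact formulas have been derived at repulsive integer couplings \cite{KYA,U}. As far as we know, no large-distance asymptotics have been proved for either family, with at least two species, on an interval of couplings.

In both models the rescaled pair correlation measure is
\[
\mathcal R^{(M)}_{ss'}=\frac1M\,\E\sum_{j\ne k:\ s(j)=s,\ s(k)=s'}\delta_{M\arg(z_j/z_k)/(2\pi)} .
\]
In the expansions below, $\sim$ means that for every $m$ the finitely many terms with decay exponent less than $m$ approximate the left side with error $O(x^{-m})$.

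\begin{thm}\label{thm:A}
In Model A, for every $\beta>0$ and $\rho\in(0,1)$, the measure $\mathcal R^{(M)}_{ss'}$ converges vaguely on $\R\setminus\{0\}$ to $(\rho_s\rho_{s'}+\hh_{ss'}(r))\,\dd r$, where $\hh_{ss'}$ is smooth and even. As $r\to+\infty$ there is a complete expansion
\begin{equation}\label{eq:expA}
\hh_{ss'}(r)\sim2\Re\sum_{k,l\ge0}\ee^{\ii(k\rho_1+l\rho_0)x}\,x^{-2l^2/a}\sum_{j\ge|k-l|}c^{ss'}_{klj}\,x^{-j}.
\end{equation}
Put
\[
\mathfrak E=\Big(\frac{a\rho_0}{a+\rho_1}\Big)^{2/(a+1)},\quad
(\xi_0,\xi_1)=\Big(-1,\,1+\frac{\rho_1}{a\rho_0}\Big),\quad
(\tilde\xi_0,\tilde\xi_1)=\Big(1+\frac1a,\,-1\Big).
\]
The contributions of $(k,l)=(0,0),(1,0),(0,1),(1,1)$ begin, respectively, with
\begin{align*}
\mathcal T_{00}&=-\frac{2(g^{-1})_{ss'}}{x^2},&
\mathcal T_{10}&=2\xi_s\xi_{s'}\,\mathfrak E\,\frac{\cos(\rho_1x)}{x^2},\\
\mathcal T_{01}&=2\tilde\xi_s\tilde\xi_{s'}\,\Gamma\Big(1+\frac2\beta\Big)^2\frac{\cos(\rho_0x)}{x^2(\rho_0x)^{4/\beta}},&
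\mathcal T_{11}&=2\rho_s\rho_{s'}\,\mathfrak E\,\Gamma\Big(1+\frac2\beta\Big)^2\frac{\cos x}{(\rho_0x)^{4/\beta}} .
\end{align*}
Moreover,
\begin{equation}\label{eq:BKT}
\hh_{ss'}(r)=\begin{cases}
\mathcal T_{00}+\mathcal T_{10}+o(r^{-2}),&0<\beta<2,\\
\mathcal T_{00}+\mathcal T_{10}+\mathcal T_{11}+o(r^{-2}),&\beta=2,\\
\mathcal T_{11}+o(r^{-4/\beta}),&\beta>2 .
\end{cases}
\end{equation}
\end{thm}

Thus the transition occurs at $\beta=2$ at every concentration, and the dominant frequency jumps there from the partial density $\rho_1$ to the total density. At $\beta=2$ the result agrees with the Forrester--Jancovici formulas recalled in \cite{FS}. As $\rho\to0$, the term $\mathcal T_{11}$ for $s=s'=0$ becomes the main term of \eqref{eq:assiotis}.

\begin{thm}\label{thm:B}
In Model B the same convergence holds, with smooth even $\hh_{ss'}$, and
\[
\hh_{ss'}(r)\sim2\Re\sum_{k\ge0}\ee^{\ii kx}x^{-2\kappa k^2}\sum_{j\ge k}c^{ss'}_{kj}\,x^{-j}.
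\]
The contributions of $k=0$ and $k=1$ begin, respectively, with
\[
-\frac{2(\delta_{ss'}+\kappa)}{x^2},\qquad
2(\delta_{ss'}+2\kappa+n\kappa^2)\,\Gamma(1+\kappa)^2\,\frac{\cos x}{x^{2+2\kappa}} .
\]
\end{thm}

The exponent $2+2\kappa=2(1-\frac1n)+\frac2{n(1-n\gamma)}$ displays spin--charge separation. Its first part does not depend on the coupling, and its second part is that of the charge mode.

Both theorems come from a structural result. For a finite measure $\mu$ on $\T$, the orthogonal polynomial ensemble $\OPE_N(\mu)$ is the determinantal process with law
\[
\frac{\mathcal V(z)^2}{N!\,D_N(\mu)}\prod_{j=1}^N\mu(\dd z_j),\qquad \mathcal V(z)=\prod_{j<k}|z_j-z_k|,
\]
where $D_N(\mu)$ is the $N\times N$ Toeplitz determinant of $\mu$. For $b>0$, let $\Theta(b)$ be the law on the unit disc with density $\frac b\pi(1-|\alpha|^2)^{b-1}$, and let $\Theta(0)$ be uniform on $\T$.

\begin{thm}\label{thm:model}
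Let $\mu$ be the random probability measure on $\T$ with independent Verblunsky coefficients $\alpha_j\sim\Theta(b_j)$.
\begin{enumerate}
\item[(i)] Let $b_j=a(M-1-j)+(N-1-j)_+$ for $0\le j<M$, so that $\mu$ has $M$ atoms. Give the label $1$ to a sample of $\OPE_N(\mu)$ and the label $0$ to the other atoms. The result has the law of Model A.
\item[(ii)] Let $b_j=(j+1)/\gamma-n\min(j+1,N)$ for $j\ge0$. Then $\mu$ is non-atomic, and $n$ conditionally independent samples of $\OPE_N(\mu)$ have the law of Model B.
\item[(iii)] For $N\ge2$, the circular $\beta$-ensemble is a mixture of ensembles $\OPE_N$ of non-atomic measures if and only if $\beta\le2$. For $\beta<2$ one may take (ii) with $n=1$ and $\gamma=1-\beta/2$.
\end{enumerate}
\end{thm}

In (i) the atoms of $\mu$ are the eigenvalues of a CMV matrix, so (i) is a random matrix model for the two-component plasma.

Two parts of the predicted picture are not proved here. We do not treat the $SU(n)$ gas with $n\ge2$ at repulsive coupling. For the higher harmonics in \eqref{eq:expA} we prove only $j\ge|k-l|$, where the prediction is $j\ge2(k-l)^2$, and similarly in Theorem \ref{thm:B}.

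\subsection{On the proof}

A Toeplitz determinant is a product of powers of $1-|\alpha_j|^2$. Biasing by it therefore preserves the independence of Verblunsky coefficients, and it also cancels the normalisation of $\OPE_N(\mu)$. In Section \ref{sec:model} we apply this to the Killip--Nenciu model \cite{KN}, and to Gaussian multiplicative chaos, whose coefficients were found by Chhaibi and Najnudel \cite{CN}. Writing an attraction as a Gaussian average is the classical Hubbard--Stratonovich device. A related bias by determinants was used for block tridiagonal matrices by Rider and Valk\'o \cite{RV}.

In Section \ref{sec:formula} we cut the sequence of coefficients at index $N$. The pair correlations become bilinear in the moments of the Schur functions of the two pieces. In the limit these moments are Laplace transforms of the area under a birth--death chain. The moment equations go back to Berezinskii's work on localisation \cite{B}. For $\Sine_\beta$, the chain and a form of the one-component formula \eqref{eq:one} appear in the work of Li, Qu, Valk\'o and Vir\'ag \cite{LQVV}.

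Section \ref{sec:asymptotics} follows the plan of \cite{A}: diagonalise the moment equations asymptotically, and control large indices uniformly in $x$. For the second task we use a hypocoercive energy, in the sense of \cite{V}, in place of Gaussian integration by parts. One constant $\mathfrak C(K)$ remains, and we find it in Section \ref{sec:constant}. For $K<1$ it follows from \eqref{eq:assiotis}. The two descriptions of the circular ensemble with $\beta<2$ then give $\mathfrak C(K+1)=(K+1)^2\mathfrak C(K)$.

\section{The determinantal representation}\label{sec:model}

We use the conventions of \cite{S}. The monic orthogonal polynomials satisfy $\Phi_{j+1}=z\Phi_j-\bar\alpha_j\Phi_j^*$ and $\Phi_{j+1}^*=\Phi_j^*-\alpha_jz\Phi_j$, and $\varphi_j$ denotes the orthonormal polynomials. The kernel of $\OPE_N(\mu)$ is $\mathcal K(z,w)=\sum_{j<N}\varphi_j(z)\overline{\varphi_j(w)}$. For a probability measure $\mu$ and $c>0$,
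\begin{equation}\label{eq:toeplitz}
D_N(c\mu)=c^N\prod_{j\le N-2}(1-|\alpha_j|^2)^{N-1-j}.
\end{equation}
Biasing $\Theta(b)$ by $(1-|\alpha|^2)^{b'}$ gives $\Theta(b+b')$ whenever $b>0$ and $b+b'>0$.

\begin{proof}[Proof of Theorem \ref{thm:model}]
(i) Start with independent $\alpha_j\sim\Theta(a(M-1-j))$. By \cite[Theorem 1 and Proposition 4.2]{KN}, the measure is then $\mu=\sum_{i\le M}\pi_i\delta_{z_i}$, where the points have density proportional to $\mathcal V(z)^{2a}$ and the weights form an independent Dirichlet$(a,\dots,a)$ vector.

By \eqref{eq:toeplitz}, biasing by $D_N(\mu)$ produces the coefficients in the statement. Given $\mu$, an $N$-subset $I$ is sampled with probability $\mathcal V(z_I)^2\prod_{i\in I}\pi_i/D_N(\mu)$. The determinants cancel, and $\E\prod_{i\in I}\pi_i$ does not depend on $I$. Hence $(z,I)$ has density proportional to $\mathcal V(z)^{2a}\mathcal V(z_I)^2$, which is \eqref{eq:plasma}.

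(ii) Start with independent $\alpha_j\sim\Theta((j+1)/\gamma)$. By \cite[Theorem 2.1]{CN}, the measure
\[
\mathfrak M=\mu\cdot\prod_{j\ge0}(1-|\alpha_j|^2)^{-1}\Big(1-\frac\gamma{j+1}\Big)
\]
has the law of the subcritical Gaussian multiplicative chaos of the field with covariance $-2\gamma\log|z-w|$. This chaos is non-atomic. By the Girsanov formula, its $m$th moment measure has density $\mathcal V^{-2\gamma}$ with respect to Haar measure on $\T^m$.

It follows that $\E\prod_{s=1}^n\big[\mathcal V(z^s)^2\,\mathfrak M^{\otimes N}(\dd z^s)\big]$ has density \eqref{eq:plasma}. So Model B is obtained by biasing with $D_N(\mathfrak M)^n$ and then taking $n$ independent samples of $\OPE_N(\mathfrak M)=\OPE_N(\mu)$, provided the bias is integrable. By \eqref{eq:toeplitz},
\[
D_N(\mathfrak M)^n=\prod_{j\ge0}(1-|\alpha_j|^2)^{-n\min(j+1,N)}\Big(1-\frac\gamma{j+1}\Big)^{nN}.
\]
Each factor is integrable because $b_j>0$. For large $j$, its first and second moments are $1+O_N(j^{-2})$. The product therefore converges in $L^1$, and the biased law is the product of the laws $\Theta(b_j)$. It is absolutely continuous with respect to the original law, so $\mu$ remains non-atomic.

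(iii) For $\beta<2$ use (ii), and for $\beta=2$ use Haar measure. Suppose that a representation exists for some $\beta>2$, with $\mu$ normalised to be a probability measure. Since $\mu$ is non-atomic, the measure $\Lambda=\E[\mu^{\otimes N}/D_N(\mu)]$ gives no mass to the diagonals. It therefore has density $c\,\mathcal V^{\beta-2}$ with $c>0$. Cut $\T$ into $m$ equal arcs $I_i$. Convexity gives $\sum_i\mu(I_i)^N\ge m^{1-N}$, so $\sum_i\Lambda(I_i^N)\ge m^{1-N}\Lambda(\T^N)$. The left side is $o(m^{1-N})$, a contradiction.
\end{proof}

\section{An exact formula for the pair correlations}\label{sec:formula}

As $j/M\to t$, the ratio $b_j/M$ tends to
\[
b(t)=\begin{cases}a(1-t)+(\rho-t)_+,&0\le t\le t_*=1,\quad\text{in Model A},\\
t/\gamma-n\min(t,1),&0\le t<t_*=\infty,\quad\text{in Model B}.\end{cases}
\]
Let $X$ be the chain on $\{0,1,2,\dots\}$ that jumps from $p$ to each of $p\pm1$ at rate $p^2/b(t)$. Its jump chain is a simple random walk absorbed at $0$, so it does not explode.

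Start $X$ from $p$ at time $t$, and run it backwards or forwards in time. For $\Re y\ge0$ define, respectively,
\[
v_p^-(t,y)=\E\,\ee^{-y\int_0^tX},\qquad v_p^+(t,y)=\E\,\ee^{-y\int_t^{t_*}X},\qquad u_p^\pm(y)=v_p^\pm(\rho,y).
\]
In Model B the forward chain is absorbed in finite time, because $\int^\infty\dd t/b(t)=\infty$. Put
\[
L^-(y)=\int_0^\rho\frac{v_1^-(t,y)-1}{b(t)}\,\dd t,\qquad L^+(y)=\int_\rho^1\frac{v_1^+(t,y)-1}{b(t)}\,\dd t,
\]
where $L^+$ is used only in Model A. These integrals converge because $\E X\le1$ for the chain started from $1$. With primes denoting $\partial_y$ and $\Delta u_p=u_{p+1}-2u_p+u_{p-1}$, let
\begin{equation}\label{eq:F}
\begin{gathered}
F^\pm=(L^\pm)''+\sum_{p\ge1}\frac{(u_p^\pm)''\,u_p^\mp}{p^2},\qquad F^0=\sum_{p\ge1}\frac{(u_p^-)'(u_p^+)'}{p^2},\\
S=\frac1{y^2}\Big(1-u_1^--\sum_{p\ge1}u_p^+\,\Delta u_p^-\Big).
\end{gathered}
\end{equation}

\begin{prop}\label{prop:formula}
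The measure $\mathcal R^{(M)}_{ss'}$ converges vaguely on $\R\setminus\{0\}$ to $\rho_s\rho_{s'}+2\Re H_{ss'}(-\ii x)$, where
\begin{align*}
&H_{11}=F^-+S,\qquad H_{01}=F^0-S,\qquad H_{00}=F^++S&&\text{in Model A},\\
&H_{ss'}=F^-+\delta_{ss'}S&&\text{in Model B}.
\end{align*}
Boundary values from $\Re y>0$ are taken term by term, and the series converge as distributions. For Model A with $N=0$, which is the circular $\beta$-ensemble, the same holds with $\rho=0$ and
\begin{equation}\label{eq:one}
H_{00}=(L^+)''+\sum_{p\ge1}p^{-2}(u_p^+)''.
\end{equation}
\end{prop}

\begin{proof}
Condition on $\mu$. A sample of $\OPE_N(\mu)$ has intensity $m_1=\mathcal K(z,z)\mu(\dd z)$. In Model A, species $0$ has intensity $m_0=\sum_i\delta_{z_i}-m_1$. Off the diagonal, the conditional covariance measure of the sample is $-|\mathcal K|^2\mu\otimes\mu$. In Model A the same is true of species $0$, and the mixed covariance has the opposite sign. In Model B different species are conditionally independent. It therefore suffices to find the limits of $\E[m_s\otimes m_{s'}]$ and $\E[|\mathcal K|^2\mu\otimes\mu]$. Both measures are rotation invariant.

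\medskip\noindent\textbf{Step 1. Cutting at index $N$.}
Let $B_j=\Phi_j/\Phi_j^*$. Let $G_j=zf_j$, where $f_j$ is the Schur function with parameters $\alpha_j,\alpha_{j+1},\dots$; in Model A put $G_M=0$. Then $B_0=1$ and
\begin{equation}\label{eq:schur}
B_{j+1}=\frac{zB_j-\bar\alpha_j}{1-\alpha_jzB_j},\qquad G_j=z\,\frac{\alpha_j+G_{j+1}}{1+\bar\alpha_jG_{j+1}} .
\end{equation}
Khrushchev's formula \cite{Kh} states that, for $|z|<1$,
\begin{equation}\label{eq:khr}
\int\frac{\xi+z}{\xi-z}\,|\varphi_j(\xi)|^2\mu(\dd\xi)=\frac{1+B_j(z)G_j(z)}{1-B_j(z)G_j(z)} .
\end{equation}
Put $A_s(z)=\sum_{k\ge1}z^k\int\xi^{-k}m_s(\dd\xi)$. By \eqref{eq:khr}, $A_1=\sum_{j<N}B_jG_j/(1-B_jG_j)$.

For a free variable $G$, let $\Xi_j(z,G)=\Phi_j^*(z)-G\Phi_j(z)$. The Szeg\H o recursion gives
\begin{equation}\label{eq:Xi}
\Xi_{j+1}(z,G)=(1+\bar\alpha_jG)\,\Xi_j\Big(z,\ z\frac{\alpha_j+G}{1+\bar\alpha_jG}\Big).
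\end{equation}
Apply $-z\partial_z\log$ with $G$ fixed, set $G=G_{j+1}(z)$, and sum over $j<N$. This shows that $A_1$ equals $-z\partial_z\log\Xi_N(z,G)$ evaluated at $G=G_N(z)$.

In Model A, \eqref{eq:Xi} also gives $\prod_i(1-z\bar z_i)=\Phi_M^*=\Psi\,\Xi_N(z,G_N)$, where $\Psi=\prod_{j=N}^{M-2}(1+\bar\alpha_jG_{j+1})$. Since $A_0+A_1=-z\partial_z\log\Phi_M^*$, we obtain
\begin{equation}\label{eq:As}
\begin{aligned}
A_1&=-z\partial_z\log\Phi_N^*+\sum_{p\ge1}\frac1p\,G_N^p\,z\partial_z(B_N^p),\\
A_0&=-z\partial_z\log\Psi+\sum_{p\ge1}\frac1p\,B_N^p\,z\partial_z(G_N^p).
\end{aligned}
\end{equation}

\medskip\noindent\textbf{Step 2. A discrete chain.}
For $\alpha\sim\Theta(b)$, let $T_b(p,q)$ be the mean squared modulus of the coefficient of $w^q$ in $((\alpha+w)/(1+\bar\alpha w))^p$. By Parseval's identity, $T_b$ is a stochastic matrix. Distinct coefficients are orthogonal, since $\alpha$ is rotation invariant. With $\zeta=z\bar w$, iterating \eqref{eq:schur} therefore gives
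\begin{align*}
U^-_{p,j}(\zeta)&:=\E\big(B_j(z)\overline{B_j(w)}\big)^p=\E\,\zeta^{X_{j-1}+\dots+X_0},\\
U^+_{p,j}(\zeta)&:=\E\big(G_j(z)\overline{G_j(w)}\big)^p=\E\,\zeta^{X_j+X_{j+1}+\cdots}.
\end{align*}
Here $X_j=p$, the chain runs downwards or upwards in its index, and the step between $i$ and $i+1$ has kernel $T_{b_i}$. We write $U_p^\pm=U^\pm_{p,N}$.

The summands in $\log\Phi_N^*=\sum_{j<N}\log(1-\alpha_jzB_j)$ are centred and orthogonal, and so are the summands in $\log\Psi$. The covariance kernels of these two functions are thus
\[
\mathcal L^-=\sum_{j<N}\sum_{p\ge1}\frac{\E|\alpha_j|^{2p}}{p^2}\,\zeta^pU^-_{p,j},\qquad
\mathcal L^+=\sum_{j=N}^{M-2}\sum_{p\ge1}\frac{\E|\alpha_j|^{2p}}{p^2}\,U^+_{p,j+1}.
\]
The pairs $(\Phi_N^*,B_N)$ and $(\Psi,G_N)$ are independent. Multiplying every $\alpha_j$ with $j\ge N$ by a common phase multiplies $G_N$ by that phase and fixes $\Psi$. Terms of \eqref{eq:As} with different $p$ are therefore orthogonal. With $D=\zeta\partial_\zeta$,
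\begin{equation}\label{eq:cov}
\begin{aligned}
\E A_1(z)\overline{A_1(w)}&=D^2\mathcal L^-+\sum_pp^{-2}(D^2U_p^-)\,U_p^+,\\
\E A_1(z)\overline{A_0(w)}&=\sum_pp^{-2}(DU_p^-)(DU_p^+),\\
\E A_0(z)\overline{A_0(w)}&=D^2\mathcal L^++\sum_pp^{-2}\,U_p^-\,(D^2U_p^+).
\end{aligned}
\end{equation}
The coefficients of these series are the Fourier coefficients of $\E[m_s\otimes m_{s'}]$ of positive index.

Next put $\nu=|\varphi_N|^2\mu$. The Christoffel--Darboux formula gives
\[
|z-w|^2|\mathcal K(z,w)|^2\,\mu\otimes\mu=\big|1-B_N(z)\overline{B_N(w)}\big|^2\,\nu\otimes\nu .
\]
By \eqref{eq:khr}, $\nu$ is the weak limit as $\varrho\uparrow1$ of the probability measures with densities $1+2\Re\sum_{p\ge1}B_N(z)^pG_N(\varrho z)^p$. Use $|B_N|=1$ on $\T$ and the phase symmetry of $G_N$, and let $\varrho\uparrow1$. The expectation of the last display then has Fourier series
\begin{equation}\label{eq:spin}
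2\Re\Big(1-U_1^--\sum_{p\ge1}U_p^+\,\Delta U_p^-\Big)(z\bar w).
\end{equation}
Each Fourier coefficient involves only finitely many $p$, because $\zeta^p$ divides $U_p^+$.

\medskip\noindent\textbf{Step 3. Estimates for the chain.}
For $b>0$ write $(\alpha+\ee^{\ii\theta})/(1+\bar\alpha\ee^{\ii\theta})=\ee^{\ii\psi(\theta)}$, so that $\psi'$ is a Poisson kernel. Given $\alpha$, the law of a step $Z$ from $p$ is given by the squared moduli of the Fourier coefficients of
\[
f=\ee^{\ii p(\psi-\theta)}=1+p(\alpha\ee^{-\ii\theta}-\bar\alpha\ee^{\ii\theta})+O_p(|\alpha|^2).
\]
Hence $\Prob(Z=\pm1)=p^2/b+O_p(b^{-3/2})$ and $\Prob(|Z|\ge2)=O_p(b^{-2})$. Also $\E Z=0$, since $\psi'$ has mean one. Finally $|f'|^2=p^2(\psi'-1)^2$ and $|f''|^2=p^4(\psi'-1)^4+p^2(\psi'')^2$. For $b\ge10$ and all $p$, this gives
\begin{equation}\label{eq:moments}
\E Z^2\le Cp^2/b,\qquad \E Z^4\le C(p^4/b^2+p^2/b).
\end{equation}

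Call the exponent of $\zeta$ in $U^\pm_{p,j}$, divided by $M$, the area. On compact time intervals where $b(t)>0$, the rescaled chain converges to $X$. Any $\varepsilon M$ steps contribute at most $p\varepsilon$ to the mean area. In Model B the limiting forward chain is absorbed in finite time. So for fixed $p$ and $j/M\to t$, the areas converge in law to those defining $v_p^\pm(t,\cdot)$.

Let $\mathsf A_p$ be the area in $U_p^+$, and assume $\rho>0$. We claim that, uniformly in large $M$,
\begin{equation}\label{eq:tail}
\Prob(\mathsf A_p\le R)\le CR^2/p^2,\qquad R\ge1 .
\end{equation}
We may assume $C_0R\le p\le RM$, with $C_0$ large. On this event the chain leaves $[p/2,2p]$ within $m=\lceil2RM/p\rceil$ steps, during which $b_j\ge cM$. Stop the martingale $X-p$ when it leaves this interval. By the Burkholder--Rosenthal inequality and \eqref{eq:moments}, its fourth moment after $m$ steps is at most
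\[
C\big[(mp^2/M)^2+m(p^4/M^2+p^2/M)\big]\le CR^2p^2 .
\]
Markov's inequality gives \eqref{eq:tail}.

\medskip\noindent\textbf{Step 4. Passage to the limit.}
Put $\zeta=\ee^{-y/M}$, so that $D=-M\partial_y$. After division by $M^2$, each line of \eqref{eq:cov} is the Laplace transform of a positive measure on $[0,\infty)$. We claim that these measures converge vaguely to those with transforms $F^-,F^0,F^+$.

For the sums over $p$ this follows from Step 3 and the weights $p^{-2}$. In $\mathcal L^\pm$, the terms with $p=1$ give Riemann sums for $(L^\pm)''$, and the terms with $p\ge2$ contribute $O(1/M)$, on any range where $b(t)$ is bounded below. Consider now an index $j$ at distance $d\le\varepsilon M$ from an endpoint where $b$ vanishes, so that $b_j\asymp d$. On a compact set the square of the area is at most a constant times the area, whose mean is $O(pd/M)$. Since $\sum_p\E|\alpha_j|^{2p}/p=1/b_j$, these indices contribute $O(\varepsilon)$ in total. This proves the claim.

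By \eqref{eq:tail}, the signed measure corresponding to the bracket in \eqref{eq:spin} likewise converges vaguely to the one with transform $y^2S$. These bounds also show that the limiting series converge as tempered distributions.

We have thus proved vague convergence of the Fourier transforms of the rescaled, $M$-periodic versions of the positive measures $\E[m_s\otimes m_{s'}]$ and $M^2|z-w|^2\,\E[|\mathcal K|^2\mu\otimes\mu]$. Multiply these measures by a nonnegative Schwartz function with compactly supported Fourier transform. L\'evy's continuity theorem then shows that the measures themselves converge vaguely. Finally $M^2|z-w|^2\to x^2=-y^2$ locally uniformly, which gives the stated formulas. If $N=0$, then $B_N=1$ and $\mathcal K=0$, and the third line of \eqref{eq:cov} gives \eqref{eq:one}.
\end{proof}

\section{Large-distance asymptotics}\label{sec:asymptotics}

From now on $y=-\ii x$ with $x>0$. Let $\tau=t$ for $v^-$ and $\tau=-t$ for $v^+$. Kolmogorov's equation reads
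\[
\partial_\tau v_p=-ypv_p+p^2\Delta v_p/b,\qquad v_0=1,\qquad|v_p|\le1 .
\]
On each side of $t=\rho$, the function $b$ is affine in $\tau$. Its slopes are
\[
(\vartheta_-,\vartheta_+)=(-a-1,\,a)\ \text{ in Model A},\qquad(\vartheta_-,\vartheta_+)=(1/\kappa,\,-1/\gamma)\ \text{ in Model B}.
\]
Setting $n=1$ in Model A, we have in both cases
\begin{equation}\label{eq:slopes}
\vartheta_-+\vartheta_+=-n .
\end{equation}
In the variable $Y=by$ the equation becomes
\begin{equation}\label{eq:ode}
\vartheta\,\frac{\dd v_p}{\dd Y}=-pv_p+\frac{p^2}Y\,\Delta v_p .
\end{equation}
Three types of solution occur.
\begin{itemize}
\item[(E)] For $v^+$ in Model A and $v^-$ in Model B, $b$ vanishes at the far end. By scaling, $v_p=e_p(\ell y;K)$ for a function $e_p$ depending only on $K=1/\vartheta>0$, where $\ell$ is the distance to that end.
\item[(I)] For $v^+$ in Model B, scaling shows that $v$ depends only on $Y$. Here $\vartheta<0$.
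\item[(R)] For $v^-$ in Model A, $b$ is bounded below and $v_p=1$ at $Y_0=b(0)y$. The generator maps $p^j$ to $O(p^j)$, so $|\partial_y^jv_p|\le C_jp^j$.
\end{itemize}
In every case the $y$-derivatives of $v_p$ are continuous on $\{\Re y\ge0,\ y\ne0\}$. For (E) and (I) this follows from \eqref{eq:ode}. In case (E) we also have $yL'=K(u_1-1)$.

\subsection{Expansion of each mode}

For every $q\ge0$, equation \eqref{eq:ode} has a formal solution $\ee^{-qY/\vartheta}|Y|^{-2q^2/\vartheta}w^q(Y)$, where $w^q_p=\delta_{pq}+O(Y^{-1})$ is a power series in $\eta=1/Y$. Since $\Delta$ is tridiagonal, the recursion for the coefficients shows that
\begin{equation}\label{eq:band}
w_p^q=O(\eta^{|p-q|}),\qquad w_0^q=\delta_{0q}.
\end{equation}
Direct substitution gives
\begin{equation}\label{eq:first}
w_1^0=\eta+(\vartheta-2)\eta^2+O(\eta^3),\quad w_2^0=2\eta^2+O(\eta^3),\quad w_1^2=-\eta+O(\eta^2).
\end{equation}

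\begin{lem}\label{lem:modes}
Fix $p$. In cases (E) and (I) there are constants $c_q$, with $c_0=1$, such that
\[
v_p\sim\sum_{q\ge0}c_q\,\ee^{-qY/\vartheta}|Y|^{-2q^2/\vartheta}w_p^q(Y).
\]
In case (I), $c_q=0$ for $q\ge1$. In case (R), uniformly in $0\le t\le\rho$,
\[
v_p\sim\sum_{q\ge0}c_q(Y_0)\,\ee^{-qyt}\,(Y/Y_0)^{-2q^2/\vartheta}w_p^q(Y),
\]
where $c_0=1$ and $c_q(Y_0)=1+O(Y_0^{-1})$ is a power series in $Y_0^{-1}$. All these expansions may be differentiated in $y$.
\end{lem}

\begin{proof}
Keep the rows $0,\dots,P$ of \eqref{eq:ode}, and regard $P^2v_{P+1}/Y$ as a forcing term in row $P$. The leading matrix of this finite system has distinct eigenvalues. By the classical theory of irregular singular points \cite[Section 12]{W}, along our ray it has a fundamental matrix
\[
W(Y)\,\mathrm{diag}\big(\ee^{-qY/\vartheta}|Y|^{-2q^2/\vartheta}\big)_{q\le P},
\]
where $W$ has an asymptotic power series beginning with the identity. As in \eqref{eq:band}, the $(p,q)$ entries of $W$ and $W^{-1}$ are $O(|Y|^{-|p-q|})$. The series of $W_{pq}$ agrees with $w_p^q$ up to $O(|Y|^{-(P-p)})$.

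Expand $(v_p)_{p\le P}$ in this basis. By variation of constants, the $q$th coefficient has derivative $O(|Y|^{2q^2/\vartheta-1-(P-q)})$.

In case (R), $Y$ and $Y_0$ are comparable. Replacing this coefficient by its value at $Y_0$ changes $v_p$ by $O(|Y|^{-|p-q|-(P-q)})=O(|Y|^{-(P-p)})$.

In cases (E) and (I), if $2q^2/\vartheta<P-q$, the coefficient converges, and replacing it by its limit causes the same error. Otherwise the whole $q$th term is $O(|Y|^{-(P-p)}\log|Y|)$. If $\vartheta<0$, boundedness of $W^{-1}v$ forces the limits with $q\ge1$ to vanish.

Since $P$ is arbitrary, the expansions follow. In cases (E) and (I) they can be differentiated by \eqref{eq:ode}. In case (R), the remainders are $O(x^{-m})$ with $m$ arbitrary and have bounded derivatives of all orders, so the Landau--Kolmogorov inequality applies.
\end{proof}

\subsection{A uniform bound for large modes}

Part (a) of the next lemma is the analogue for $e_p$ of \cite[Lemma 3.1]{A}. For $x$ in a compact set, a stronger bound is proved in \cite{LQVV}.

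\begin{lem}\label{lem:tail}
Fix $K,m,x_0>0$.
\begin{enumerate}
\item[(a)] $|e_p(-\ii x;K)|\le Cp^{-m}$ for all $p\ge1$ and $x\ge x_0$.
\item[(b)] There is $P$ such that $|e_p(-\ii x;K)|\le C(px)^{-m}$ for all $p>P$ and $x\ge x_0$.
\end{enumerate}
The same bounds hold for each derivative in $x$.
\end{lem}

\begin{proof}
Use the time $\sigma=\log x$. Then $v_p=e_p(-\ii x;K)$ solves $\dot v=\ii xpv+Kp^2\Delta v$. For dyadic $Q$ put
\[
n_Q^2=\sum_{Q\le p<2Q}|v_p|^2,\qquad\tilde n_Q^2=n_{Q/2}^2+n_Q^2+n_{2Q}^2 .
\]
Let $\chi$ be smooth, equal to one on $[1,2]$ and supported in $[2/3,3]$. For large $Q$, regard $\omega_p=\chi(p/Q)v_p$ as an element of $\ell^2(\mathbb Z)$, with inner product conjugate linear in the first argument. Write $\nabla\omega_p=\omega_{p+1}-\omega_p$. Commuting the cutoff with $\Delta$ gives
\begin{equation}\label{eq:local}
\dot\omega=\ii xp\,\omega-\nabla^*(Kp^2\nabla\omega)+Q\nabla^*f+\tilde f,\qquad\|f\|+\|\tilde f\|\le C\tilde n_Q .
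\end{equation}

Let $(\mathsf S\omega)_p=\omega_{p+d}$ with $d=\lfloor\sqrt Q\rfloor$. For $x\ge x_0$ define
\[
\mathcal E=\|\omega\|^2-\delta\,\Im\langle\omega,\mathsf S\omega\rangle,\qquad\delta=\frac{x_0}{128x},
\]
so that $\mathcal E\asymp\|\omega\|^2$. The first term of \eqref{eq:local} contributes to $\dot{\mathcal E}$ the amount
\[
-\delta xd\,\Re\langle\omega,\mathsf S\omega\rangle\le-\frac{x_0d}{128}\Big(\|\omega\|^2-\frac{d^2}2\|\nabla\omega\|^2\Big).
\]
The second term contributes at most $-KQ^2\|\nabla\omega\|^2/4$. Indeed, $\mathsf S$ commutes with $\nabla$, we have $\delta\le1/128$, and $Q/2\le p\le4Q$ on the support of $\nabla\omega$. The remaining terms, including the one from $\dot\delta$, contribute at most $C\tilde n_Q(Q\|\nabla\omega\|+\|\omega\|)$. Since $d^3=o(Q^2)$, we obtain
\[
\dot{\mathcal E}\le-c\sqrt Q\,\mathcal E+C\tilde n_Q^2 .
\]
Integrating over a time interval of length $\varepsilon$ gives
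\begin{equation}\label{eq:gain}
n_Q^2(\sigma)\le C_\varepsilon Q^{-1/2}\sup_{[\sigma-\varepsilon,\sigma]}\tilde n_Q^2,\qquad\ee^{\sigma-\varepsilon}\ge x_0 .
\end{equation}
Start from $n_Q^2\le Q$ and iterate \eqref{eq:gain} finitely many times. As $x_0$ is arbitrary, this proves (a).

For (b), let $\mathcal N(\sigma)=\sup_{Q\ge Q_0}n_Q^2(\sigma)$, which is bounded by (a). By Lemma \ref{lem:modes}, $v_p$ decays with exponent at least $\min_q(2Kq^2+|p-q|)$, and this tends to infinity with $p$. So $n_{Q_0/2}^2=O(x^{-m})$ when $Q_0$ is large. For such $Q_0$, \eqref{eq:gain} with $\varepsilon=1$ gives
\[
\mathcal N(\sigma)\le\tfrac12\ee^{-m}\sup_{[\sigma-1,\sigma]}\mathcal N+C\ee^{-m\sigma}.
\]
Hence $\ee^{m\sigma}\mathcal N(\sigma)$ is bounded. Since $m$ is arbitrary, a geometric mean with (a) proves (b). The bounds on derivatives follow from \eqref{eq:ode}.
\end{proof}

\subsection{The leading harmonics}

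Let $\mathfrak C(K)$ be the coefficient of $\ee^{\ii x}x^{-2K}$ in the expansion of $e_1(-\ii x;K)$.

\begin{prop}\label{prop:asym}
Theorems \ref{thm:A} and \ref{thm:B} hold with each expression $\Gamma(1+K)^2\cos(\cdot)$ replaced by $\Re[\mathfrak C(K)\ee^{\ii(\cdot)}]$, where $K=1/a$ in Model A and $K=\kappa$ in Model B.
\end{prop}

\begin{proof}
\textbf{Step 1. Form of the expansion.}
In each model one of $u^\pm$ is of type (E). The other grows at most polynomially in $p$, as do its derivatives, uniformly for $x\ge x_0$. By Lemma \ref{lem:tail}, the series \eqref{eq:F} converge with all derivatives, so $\hh_{ss'}=2\Re H_{ss'}(-\ii x)$ is smooth. It is even because $H_{ss'}$ is real for real $y$. The same lemma shows that, up to any given order, only finitely many $p$ contribute. We may therefore insert the expansions of Lemma \ref{lem:modes}. Summation by parts puts $S$ in the symmetric form
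\begin{equation}\label{eq:Ssym}
S=y^{-2}\sum_{p\ge0}(u^-_{p+1}-u_p^-)(u^+_{p+1}-u_p^+).
\end{equation}

Call $(k,l)$ the part formed from $q=k$ in $u^-$ and $q=l$ in $u^+$. In Model B only $l=0$ occurs. By \eqref{eq:band}, its contribution to the sums in \eqref{eq:F} carries a factor $O(x^{-|k-l|})$, in addition to the power $x^{-2Kq^2}$ from the solution of type (E).

The functions $L^\pm$ are integrals of $(v_1-1)\,\dd Y/(\vartheta Y)$. After repeated integration by parts, their $q$th harmonic, for $q\ge1$, carries a factor $O(x^{-q})$. We include it in $(q,0)$ or $(0,q)$. In case (R), the endpoint $t=0$ adds only a non-oscillating power series. This proves the form of both expansions.

\medskip\noindent\textbf{Step 2. The non-oscillating part.}
This part of $S$ is $y^{-2}+O(y^{-3})$. For $L''$ it is $Ky^{-2}+O(y^{-3})$ in case (E) and $O(y^{-3})$ in case (R). The sums in $F^\pm$ and $F^0$ contribute $O(y^{-4})$. In Model A,
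\[
(g^{-1})_{00}=1+1/a,\qquad(g^{-1})_{01}=-1,\qquad(g^{-1})_{11}=1 .
\]
So in both models the leading term of $H_{ss'}$ is $(g^{-1})_{ss'}y^{-2}$.

\medskip\noindent\textbf{Step 3. The harmonics $(1,0)$ and $(0,1)$.}
Let $b=b(\rho)$, $\eta=1/(by)$ and $\lambda=\rho/b$. Let $V=V_-$ be the $q=1$ part of $u_1^-$, so that $V'=-\rho V(1+O(\eta))$. Along \eqref{eq:ode} we have $\vartheta_-\,\dd V/\dd Y=-V(1+2\eta+O(\eta^2))$. Integrating $\eta V/\vartheta_-$ in $Y$, the first harmonic of $L^-$ is therefore
\[
V\big(-\eta+(\vartheta_-+2)\eta^2+O(\eta^3)\big).
\]
By \eqref{eq:first} and \eqref{eq:slopes}, up to $O(Vy^{-3})$ the $(1,0)$ part of $F^-$ is
\begin{align*}
&\big[V(-\eta+(\vartheta_-+2)\eta^2)\big]''+V''\big(\eta+(\vartheta_+-2)\eta^2\big)\\
&\qquad=-2V'\eta'-n\eta^2V''=-(2\lambda+n\lambda^2)\,V/y^2 .
\end{align*}
To the same accuracy, the $(1,0)$ parts of $F^0$, $F^+$ and $S$ are $\lambda V/y^2$, $0$ and $-V/y^2$. For $S$ we used the term $p=0$ of \eqref{eq:Ssym}.

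In Model B we have $\lambda=\kappa$ and $V\approx\mathfrak C(\kappa)\ee^{\ii x}x^{-2\kappa}$. Since $y^2=-x^2$, this gives the claimed term.

In Model A, the $(1,0)$ parts of $H_{11},H_{01},H_{00}$ begin with $(1+\lambda)^2$, $-(1+\lambda)$ and $1$ times $V/x^2$. Here $\lambda=\rho_1/(a\rho_0)$ and
\[
V_-\approx\big(b(\rho)/b(0)\big)^{2/(a+1)}\ee^{\ii\rho_1x}=\mathfrak E\,\ee^{\ii\rho_1x},
\]
which gives $\mathcal T_{10}$. Exchanging the two sides gives $\mathcal T_{01}$, now with $\lambda=\rho_0/b=1/a$ and $V_+\approx\mathfrak C(1/a)\ee^{\ii\rho_0x}(\rho_0x)^{-2/a}$.

\medskip\noindent\textbf{Step 4. The remaining harmonics of Model A.}
The leading $(1,1)$ terms come from $p=1$ in $F^\pm$ and $F^0$. They equal $\rho_s\rho_{s'}V_-V_+$, which gives $\mathcal T_{11}$.

Every other harmonic with $l\ge1$ has exponent greater than $2/a$. The harmonics $(k,0)$ with $k\ge3$ are $O(x^{-3})$. To prove \eqref{eq:BKT}, it remains to show that $(2,0)$ is also $O(x^{-3})$.

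This is immediate for $F^0$, $F^+$ and $S$. Let $V_2$ be the $q=2$ part of $u_2^-$. By \eqref{eq:first}, the corresponding part of $u_1^-$ begins with $-\eta V_2$, so that of $L^-$ begins with $\eta^2V_2/2$. The terms $L^-$, $p=1$ and $p=2$ of $F^-$ thus contribute
\[
\Big(\frac12-1+\frac12\Big)\eta^2V_2''+O(x^{-3})=O(x^{-3}).\qedhere
\]
\end{proof}

\section{Identification of the oscillatory coefficient}\label{sec:constant}

\begin{prop}\label{prop:constant}
For every $K>0$, we have $\mathfrak C(K)=\Gamma(1+K)^2$.
\end{prop}

\begin{proof}
Let $\beta=2/K$. The pair correlation measures of the circular $\beta$-ensemble converge to that of $\Sine_\beta$ \cite[Proposition 2.15]{AN}. Hence $\hh_\beta=2\Re H_{00}(-\ii x)$, with $H_{00}$ given by \eqref{eq:one} and $u_p^+=e_p(y;K)$. By Lemmas \ref{lem:modes} and \ref{lem:tail}, $\hh_\beta$ has a complete expansion. Its non-oscillating part is $O(x^{-2})$, and its $q$th harmonic is $O(x^{-2Kq^2})$. Its first harmonic begins with
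\begin{equation}\label{eq:harm1}
2\Re\big[\mathfrak C(K)\ee^{\ii x}\big]x^{-2K}.
\end{equation}
For $K<1$, comparison with \eqref{eq:assiotis} gives the claim. For $K=1$ it follows from $\hh_2=2(\cos x-1)/x^2$.

Now let $\kappa>0$. Model B with $n=1$ and $\gamma=\kappa/(1+\kappa)$ is the circular ensemble with $K=1+\kappa$. By Proposition \ref{prop:asym}, the first harmonic of its pair correlation begins with
\[
2(1+\kappa)^2\,\Re\big[\mathfrak C(\kappa)\ee^{\ii x}\big]x^{-2-2\kappa}.
\]
The coefficients of such expansions are unique. Comparison with \eqref{eq:harm1} gives $\mathfrak C(1+\kappa)=(1+\kappa)^2\mathfrak C(\kappa)$. The function $\Gamma(1+K)^2$ satisfies the same relation, so the claim extends from $(0,1]$ to all $K>0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Insert Proposition \ref{prop:constant} into Proposition \ref{prop:asym}.
\end{proof}

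\end{document}
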